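# Pseudo-Conformal Blow-up with Arbitrary Finite Energy Radiation for the Mass Critical Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing cubic Schrödinger equation on $\mathbb R^2$. We prove that every $u^*\in H^1$ is the radiation profile of solutions which blow up at the pseudo-conformal rate, with any prescribed limiting speed. This removes the smoothness and vanishing hypotheses from the theorem of Bourgain and Wang. We also prove that, near the ground state mass and without symmetry, the pseudo-conformal rate is isolated: it admits no logarithmic correction, and no rate $(T-t)^{-\nu}$ with $1<\nu<\frac32$ occurs. Both results come from one relation between the radiation and the second derivative of the soliton length scale. The proofs use the spectral property of Merle and Raphaël.

## 1. Introduction

This paper concerns the equation
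$$i\partial_tu+\Delta u+|u|^2u=0,\qquad x\in\mathbb R^2.\tag{1.1}$$
It is locally well posed in $H^1$, and it conserves the mass $\|u\|_2^2$ and the energy
$$E_{NLS}(u)=\tfrac12\|\nabla u\|_2^2-\tfrac14\|u\|_4^4 .$$
The scaling $u\mapsto\sigma u(\sigma^2t,\sigma x)$ preserves the mass. Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. For $\omega>0$ and $t<0$, (1.1) has the explicit solution
$$S_\omega(t,x)=\frac1{\omega|t|}Q\Big(\frac{x}{\omega|t|}\Big)\exp\Big(-\frac{i|x|^2}{4|t|}+\frac{i}{\omega^2|t|}\Big).$$

Suppose that a solution has mass slightly above $\|Q\|_2^2$ and blows up at a finite time $T$. By [R], [MR4], either it obeys the log-log law $\|\nabla u(t)\|_2^2\approx\log|\log(T-t)|/(T-t)$, or
$$\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}.\tag{1.2}$$
In both cases, by [MR3],
$$u(t,x)=\frac{e^{i\gamma(t)}}{\lambda(t)}Q\Big(\frac{x-x(t)}{\lambda(t)}\Big)+u^*(x)+v_e(t,x),\qquad \|v_e(t)\|_2\to0,\tag{1.3}$$
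and in case (1.2) the radiation profile $u^*$ belongs to $H^1$. We address two questions about case (1.2). Which functions $u^*$ occur? Can the radiation make the rate slightly faster than that of $S_\omega$?

**Definition 1.1.** A solution which blows up at time $T$ does so *at the pseudo-conformal rate* if $(T-t)\|\nabla u(t)\|_2$ has a finite positive limit. It *has exponent* $\nu$ if $\log\|\nabla u(t)\|_2/|\log(T-t)|\to\nu$.

We prove two theorems.

**Theorem 1.1.** *Let $u^*\in H^1(\mathbb R^2)$ and $\omega_0>0$. There exist $t_0<0$ and a solution $u\in C([t_0,0),H^1)$ of (1.1), of the form (1.3), such that*
$$\lim_{t\to0^-}\frac{\lambda(t)}{|t|}=\omega_0,\qquad |x(t)|\le C|t|,\qquad \|v_e(t)\|_2\le C|t|^{1/3},\qquad\|v_e(t)\|_{H^1}\le C .$$
*In particular, $u$ blows up at $t=0$ at the pseudo-conformal rate.*

**Theorem 1.2.** *There exists $\alpha^*>0$ with the following property. Let $u$ be an $H^1$ solution of (1.1) with $\|u\|_2^2<\|Q\|_2^2+\alpha^*$, which blows up at $T<\infty$ and does not obey the log-log law. Assume one of the following.*

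*(a) $\|\nabla u(t)\|_2\lesssim(T-t)^{-\nu}$ for some $\nu<\frac54$.*

*(b) $u$ has an exponent $\nu<\frac32$.*

*Then $u$ blows up at the pseudo-conformal rate.*

**Remark 1.1.** Theorem 1.1 assumes no smallness, symmetry, extra regularity or vanishing of $u^*$. Together with [MR3], it answers the first question: near the ground state mass, the profiles in case (1.2) are exactly the $H^1$ functions of small mass.

**Remark 1.2.** Theorem 1.2 excludes every exponent in $(1,\frac32)$. It also excludes the rate $|\log(T-t)|/(T-t)$, which does occur with two or more bubbles [MaR]. We do not treat exponents $\nu\ge\frac32$, and we do not prove that $\frac54$ and $\frac32$ are optimal.

**Remark 1.3.** Like the log-log theory, both theorems rely on the spectral property (F2) below. Its published proof in dimension two [FMR] is numerically assisted.

We next discuss earlier work. Bourgain and Wang [BW] obtained solutions as in Theorem 1.1 when $u^*$ is smooth, decaying, and vanishes to high order at the origin. The vanishing decouples the radiation from the soliton. Merle, Raphaël and Szeftel [MRS] lowered the required regularity, still under a vanishing assumption, and proved that these solutions are unstable. Krieger and Schlag [KS] constructed a codimension one family of pseudo-conformal solutions in dimension one.

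Martel and Raphaël [MaR] describe the existence of rates faster than $(T-t)^{-1}$ as a long-standing problem, and construct such a rate with several bubbles. The earlier restriction on rates near the ground state is Raphaël's dichotomy, quoted above; see [KK] for a recent universal bound. Continua of rates are known for the critical gKdV equation [MMR]. For the radial self-dual Chern–Simons–Schrödinger equation, prescribed radiation produces every exponent $\nu>1$ [KKO]. Theorem 1.2 shows that (1.1) behaves differently.

Our strategy comes from Pillai's work on the Yang–Mills equation [Pi]; see also [JLR]. There, $\lambda''$ is expressed through the radiation seen by the soliton. Finite energy of the radiation then forces $\lambda$ to converge, while leaving its limit free. Here the same happens to $\lambda'$.

We use several other known ideas. The virial estimate (5.13) and its correction term are adapted from [MR1], [MR2], and Lemma 6.1 from [R]. Virial arguments exclude eigenvalues in [Pe], [MS]. The localization property behind Section 4.3 goes back to [BP], [Cu]. The logarithmic integral equation in Section 7 is that of planar point interactions [CCF], and the final compactness argument follows [M].

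## 2. Notation

We write $\varepsilon=\varepsilon_1+i\varepsilon_2$, $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, $\Lambda=1+y\cdot\nabla$, and $c_Q=\frac14\|yQ\|_2^2$. The symmetric bilinear form of a quadratic form $n$ is $n(\cdot,\cdot)$. Small positive constants are denoted by $\delta$. If $T$ is the blow-up time, then $h=T-t$. We write $f\lessapprox g$ if $f\le C_\sigma h^{-\sigma}g$ for every $\sigma>0$.

Let $\mathcal H=L^2(\langle y\rangle^{-8}dy)$ and $\mathcal H'=L^2(\langle y\rangle^{8}dy)$. Let $\mathcal D$ be the space with norm $\|\varepsilon\|_{\mathcal D}^2=\|\nabla\varepsilon\|_2^2+\|\varepsilon\|_{\mathcal H}^2$. In two dimensions, $C_c^\infty$ is dense in $\mathcal D$, and
$$\|\langle y\rangle^{-2}\varepsilon\|_2\lesssim\|\nabla\varepsilon\|_2+\|\varepsilon\|_{L^2(|y|\le1)}.$$
In particular, $\mathcal D$ embeds compactly in $\mathcal H$.

Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. Define the real-linear operators
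$$V\varepsilon=2Q^2\varepsilon+Q^2\bar\varepsilon,\qquad\mathcal L=1-\Delta-V,\qquad A=-i\mathcal L .$$
Let $\rho$ be the radial Schwartz solution of $L_+\rho=|y|^2Q$. Then [W]
$$L_-Q=0,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q,$$
$$\langle\Lambda Q,Q\rangle=0,\qquad\langle\Lambda Q,|y|^2Q\rangle=-4c_Q,\qquad\langle\rho,Q\rangle=2c_Q .$$
Thus $A$ is nilpotent on $\mathcal N=\operatorname{span}\{iQ,\Lambda Q,i|y|^2Q,\rho,\partial_jQ,iy_jQ\}$. Let $\mathcal O$ be the set of functions orthogonal to $i\mathcal N$. The projection $P$ onto $\mathcal O$ along $\mathcal N$ commutes with $A$.

We use the following published results.

**(F1)** [W]. On $\mathcal O\cap H^1$, $\langle\mathcal L\varepsilon,\varepsilon\rangle\gtrsim\|\varepsilon\|_{H^1}^2$.

**(F2)** [MR1], [FMR]. Let
$$H(\varepsilon)=\|\nabla\varepsilon\|_2^2+\int Q\,(y\cdot\nabla Q)(3\varepsilon_1^2+\varepsilon_2^2).$$
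If $\varepsilon\in H^1$, $\varepsilon_1\perp Q,\Lambda Q,y_jQ$, and $\varepsilon_2\perp\Lambda Q,\Lambda^2Q,\partial_jQ$, then $H(\varepsilon)\gtrsim\|\varepsilon\|_{\mathcal D}^2$. By density, this also holds in $\mathcal D$.

**(F3)** [R], [MR4]. If $\alpha^*$ is small, a solution as in the first two sentences of Theorem 1.2 satisfies (1.2). For $t$ near $T$, after a scaling, a translation and a phase rotation, $u(t)$ is within $o_{\alpha^*\to0}(1)$ of $Q$ in $H^1$.

**(F4)** [BW]. Let $u^*\in C_c^\infty(\mathbb R^2\setminus\{0\})$, let $z$ solve (1.1) with $z(0)=u^*$, and let $\omega>0$. Then (1.1) has a solution with $\|u(t)-S_\omega(t)-z(t)\|_{H^1}=O(t^2)$ as $t\to0^-$.

## 3. Summary of the proof

The argument has three steps.

**1. The radiation near the soliton.** Up to a phase, we write the rescaled solution as $Q+\varepsilon$, and we use the time $s$ given by $ds=dt/\lambda^2$. We show that $\varepsilon$ is locally close to one solution of the linearized equation at the edge of the continuous spectrum. This solution grows like $w\log|y|$, for a complex amplitude $w$. Finite energy makes the remainder small in $L^2(ds)$.

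**2. The modulation equation.** To leading order, we obtain
$$c_Q\lambda^3\lambda''=-2\tilde\mu-\pi|w|^2.$$
Here $2\tilde\mu$ is the excess mass of the soliton, corrected so that its derivative is cubic. The constant $\pi$, and hence the sign of the last term, comes from a Pohozaev identity. Since $w$ oscillates like $e^{-is}$, cubic expressions in $w$ have no mean. This makes $\tilde\mu$ much smaller than its natural size $\lambda^2$.

**3. Solving the modulation equation.** It follows that $\lambda$ is almost concave. A positive concave function cannot vanish faster than linearly, and this leads to Theorem 1.2. For Theorem 1.1, we show that $w/\lambda$ is bounded by the size of the free radiation at the soliton, divided by $|\log h|$. Hardy's inequality then makes $\lambda''$ integrable for every $u^*\in H^1$. The resulting estimates are uniform over Bourgain–Wang solutions whose profiles converge to $u^*$.

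## 4. The linearized equation

For $E\ge0$ and complex functions $f,g$, consider the system
$$(-\Delta+1-E)f=F,\qquad(-\Delta+1+E)g=G,\qquad F=Q^2(2f+g),\quad G=Q^2(2g+f).\tag{4.1}$$
A solution gives the periodic solutions
$$\varepsilon(s)=we^{-iEs}f+\overline{we^{-iEs}g},\qquad w\in\mathbb C,\tag{4.2}$$
of $\varepsilon_s=A\varepsilon$. If $E>0$, they lie in $\mathcal O$, because $(1-P)\varepsilon(s)$ is a polynomial in $s$.

Define the following quadratic forms, all bounded on $\mathcal H$:
$$J(\varepsilon)=\frac{\langle\varepsilon_1,\Lambda Q\rangle\langle\varepsilon_2,\Lambda^2Q\rangle}{\|\Lambda Q\|_2^2},\qquad\dot J(\varepsilon)=2J(\varepsilon,A\varepsilon),\qquad\Gamma(\varepsilon)=\int Q\Lambda Q\,(3\varepsilon_1^2+\varepsilon_2^2).$$
This section proves two propositions.

**Proposition 4.1.** *(i) On $\mathcal O\cap\mathcal D$, $H(\varepsilon)+\dot J(\varepsilon)\gtrsim\|\varepsilon\|_{\mathcal D}^2$.*

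*(ii) For $E=1$, (4.1) has a real radial solution $(f_*,g_*)$ with $g_*$ Schwartz, $\int F_*=-2\pi$, and $f_*=\log|y|+O(1)$ at infinity. We write $\Theta(w)=wf_*+\bar wg_*$, so that $\|\Theta(w)\|_{\mathcal H}\approx|w|$.*

*(iii) There is a quadratic form $n(\varepsilon)=n(P\varepsilon)$, bounded on $L^2(\langle y\rangle^{-k}dy)$ for every $k\ge 0$, and a real constant $\kappa_0$, such that*
$$2n(\varepsilon,A\varepsilon)=\operatorname{Im}\int Q^2\varepsilon^2\quad\text{for Schwartz }\varepsilon\in\mathcal O,\tag{4.3}$$
$$\mathcal E(\varepsilon):=\|\nabla\varepsilon\|_2^2-\langle V\varepsilon,\varepsilon\rangle+2n(\varepsilon)\gtrsim\|\varepsilon\|_{\mathcal D}^2\quad\text{on }\mathcal O\cap\mathcal D,\tag{4.4}$$
$$(\Gamma-2n)(\Theta(w))=\pi|w|^2+\kappa_0\operatorname{Re}w^2.\tag{4.5}$$

Fix a real radial $\chi_0\in C_c^\infty$ with integral $1$. Let $\operatorname{av}f=\int f\chi_0$ and $\Pi f=f-\operatorname{av}f$. Define
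$$\mathcal RF(s)=i\int_0^\infty\Pi e^{i\tau(\Delta-1)}F(s-\tau)\,d\tau .$$
Since $\Pi$ annihilates constants, we may subtract from the Schrödinger kernel its value at $y=0$. This gives
$$\|\Pi e^{i\tau\Delta}\|_{\mathcal H'\to\mathcal H}\lesssim\langle\tau\rangle^{-2}.\tag{4.6}$$

**Proposition 4.2.** *Let $\eta\in L^2(\mathbb R,\mathcal H)\cap L^\infty(\mathbb R,\mathcal H)$, and let*
$$e=\|\Pi\eta-\mathcal RV\eta\|_{L^2\mathcal H}+\|\operatorname{av}(i\eta_s-\mathcal L\eta)\|_{L^2}+\|(1-P)\eta\|_{L^2\mathcal H}.$$
*There is a function $w$ with $\|w\|_{L^q}\lesssim\|\eta\|_{L^q\mathcal H}$ for $q=2,\infty$, and*
$$\|\eta-\Theta(w)\|_{L^2\mathcal H}+\|w_s+iw\|_{L^2}\lesssim e .$$

### 4.1. The virial form

For Schwartz functions, $H(\varepsilon)=\langle L_+\varepsilon_1,\Lambda\varepsilon_1\rangle+\langle L_-\varepsilon_2,\Lambda\varepsilon_2\rangle$. Also,
$$\|\Lambda Q\|_2^2\,\dot J(\varepsilon)=\langle\varepsilon_2,L_-\Lambda Q\rangle\langle\varepsilon_2,\Lambda^2Q\rangle-\langle\varepsilon_1,\Lambda Q\rangle\langle\varepsilon_1,L_+\Lambda^2Q\rangle .$$
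Polarizing, we find
$$H(\varepsilon,\Lambda Q)=\tfrac12\langle\varepsilon_1,L_+\Lambda^2Q\rangle+\langle\varepsilon_1,\Lambda Q\rangle=-\dot J(\varepsilon,\Lambda Q),$$
$$H(\varepsilon,iQ)=\tfrac12\langle\varepsilon_2,L_-\Lambda Q\rangle=-\dot J(\varepsilon,iQ).$$

Given $\varepsilon\in\mathcal O\cap\mathcal D$, choose $a_1,a_2$ so that $\varepsilon'=\varepsilon-a_1\Lambda Q-ia_2Q$ satisfies the conditions in (F2). Then $(H+\dot J)(\varepsilon)=H(\varepsilon')$. The conditions $\varepsilon_1\perp|y|^2Q$ and $\varepsilon_2\perp\rho$ give $|a_1|+|a_2|\lesssim\|\varepsilon'\|_{\mathcal H}$. This proves (i).

**Lemma 4.3.** *Let $(f,g)$ be a smooth bounded solution of (4.1) with $|\nabla f|+|\nabla g|\lesssim\langle y\rangle^{-2}$. If the functions (4.2) lie in $\mathcal O$, then $f=g=0$.*

*Proof.* Let $Z=\chi(y/R)y$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Let $\Lambda_R=Z\cdot\nabla+\frac12\operatorname{div}Z$. For the solutions (4.2),
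$$\frac d{ds}\langle\varepsilon_1,\Lambda_R\varepsilon_2\rangle=\int\partial_jZ_k\operatorname{Re}(\partial_j\varepsilon\,\partial_k\bar\varepsilon)+\frac14\int\nabla\operatorname{div}Z\cdot\nabla|\varepsilon|^2+\int Q(Z\cdot\nabla Q)(3\varepsilon_1^2+\varepsilon_2^2).$$
The right side is $H(\varepsilon)+O(R^{-1})$. Hence $H(\varepsilon(s))$ has time average zero. So does $\dot J(\varepsilon(s))$, and (i) gives $\varepsilon=0$ for every $w$. ∎

### 4.2. The threshold solution

For real $E\neq1$, let $R(E)=(-\Delta+1-E-i0)^{-1}$. On the time frequency $e^{-iEs}$, the operator $\mathcal R$ acts as $\mathcal R(E)=\Pi R(E)$.

For $\tau>0$, the operator in (4.6) is compact and norm continuous in $\tau$. Therefore $\mathcal R(E):\mathcal H'\to\mathcal H$ is compact, is norm continuous on $\mathbb R$, and tends to $0$ as $|E|\to\infty$. For small $d=|E-1|$, (4.6) and the expansion of the Hankel function at $0$ give
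$$\|\mathcal R(E)-\mathcal R(1)\|\lesssim d|\log d|,\qquad\operatorname{av}R(E)F=-\frac{\log d}{4\pi}\int F+O(\|F\|_{\mathcal H'}),\tag{4.7}$$
and $\mathcal R(1)F=-\frac1{2\pi}\Pi(\log|\cdot|*F)$.

Consider the map
$$\mathcal H^2\ni(f,g)\mapsto(\Pi f-\mathcal R(1)F,\ g-R(-1)G)\in\Pi\mathcal H\times\mathcal H .$$
It is Fredholm of index one, so its kernel is nontrivial. Elements of the kernel solve (4.1) with $E=1$. By elliptic regularity, $F$, $G$ and $g$ are Schwartz.

If $\int F=0$, then $f$ is bounded and $\nabla f=O(|y|^{-2})$, so Lemma 4.3 gives $f=g=0$. The kernel is therefore spanned by one element with $\int F_*=-2\pi$. By uniqueness, this element is real and radial. This proves (ii).

Multiply the two equations by $y\cdot\nabla f_*$ and $y\cdot\nabla g_*$, add them, and integrate over a large disc. Since $y\cdot\nabla f_*\to1$, the boundary term tends to $-\pi$. We obtain
$$2\int Q\Lambda Q\,(f_*^2+f_*g_*+g_*^2)-2\|g_*\|_2^2=\pi.\tag{4.8}$$

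### 4.3. The quadratic form $n$

The group $e^{sA}$ preserves $\mathcal O\cap H^1$ and the form $\langle\mathcal L\cdot,\cdot\rangle$. By (F1), this form is an inner product there, and $A$ is skew-adjoint for it.

The operator $A$ is a relatively compact perturbation of $A_0=-i(1-\Delta)$. Hence its spectrum in $(-i,i)$ consists of eigenvalues with Schwartz eigenfunctions. Lemma 4.3 excludes these, so $|A|\ge1$ on $\mathcal O\cap H^1$. On this space, define
$$2n(\varepsilon)=\|\varepsilon\|_2^2-\langle\mathcal L|A|^{-1}\varepsilon,\varepsilon\rangle.$$
The last term is conserved by $e^{sA}$, and $\langle A\varepsilon,\varepsilon\rangle=\operatorname{Im}\int Q^2\varepsilon^2$. This gives (4.3).

Next we show that $n$ is localized. We have
$$A|A|^{-1}=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}(\tau-A)^{-1}d\tau,$$
and the same integral for $A_0$ equals $-i$. Since $\mathcal L=iA$ and $A=A_0+iV$, the resolvent identity gives
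$$n(\varepsilon)=\langle\mathcal K\varepsilon,P\varepsilon\rangle,\qquad\mathcal K=\frac1{2\pi}\int_{\mathbb R}(\tau-A_0)^{-1}V(\tau-A)^{-1}P\,d\tau .\tag{4.9}$$

The multiplier $(\tau-A_0)^{-1}$ has norm $O(\langle\tau\rangle^{-1})$ on every polynomially weighted $L^2$ space. It has norm $O(1)$ from that space to the corresponding weighted $H^1$ space. Also, $(\tau-A)^{-1}P$ has norm $O(\langle\tau\rangle^{-1})$ on $H^1$, and
$$(\tau-A)^{-1}P=P(\tau-A_0)^{-1}+(\tau-A)^{-1}P\,iV(\tau-A_0)^{-1}.$$
Thus $(\tau-A)^{-1}P$ has norm $O(\langle\tau\rangle^{-1})$ on $L^2(\langle y\rangle^{-k})$. It follows that $\mathcal K$ maps $L^2(\langle y\rangle^{-k})$ to $L^2(\langle y\rangle^{k})$, and (4.9) extends $n$ as required.

Since $A\Theta(w)=\Theta(-iw)$, we have
$$V(\tau-A)^{-1}P\Theta(w)=\frac{wF_*}{\tau+i}+\frac{\bar wG_*}{\tau-i}.$$
Computing (4.9) by residues gives $\mathcal K\Theta(w)=\bar w(2-\Delta)^{-1}G_*=\bar wg_*$. Hence
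$$n(\Theta(w))=|w|^2\|g_*\|_2^2+\langle f_*,g_*\rangle\operatorname{Re}w^2.$$
Now (4.5) follows from (4.8) and the identity $3\varepsilon_1^2+\varepsilon_2^2=2|\varepsilon|^2+\operatorname{Re}\varepsilon^2$.

It remains to prove (4.4). Since $1-x\ge\frac14(1-x^2)^2$ on $[0,1]$, we have on $\mathcal O\cap H^1$
$$\mathcal E(\varepsilon)=\langle\mathcal L(1-|A|^{-1})\varepsilon,\varepsilon\rangle\gtrsim\|(1+A^{-2})\varepsilon\|_{H^1}^2\gtrsim\|(A^2+1)\varepsilon\|_{H^{-3}}^2 .$$
By density, $\mathcal E\ge0$ on $\mathcal O\cap\mathcal D$, and any null vector satisfies $(A^2+1)\varepsilon=0$.

For such a vector, $f=\frac12(\varepsilon+iA\varepsilon)$ and $\bar g=\frac12(\varepsilon-iA\varepsilon)$ define a tempered solution of (4.1) with $E=1$. Then $g$ and $F$ are Schwartz, and $\nabla f=\nabla\varepsilon-\nabla\bar g\in L^2$. This forces $\int F=0$ and $f=\text{const}-\frac1{2\pi}\log|\cdot|*F$. Lemma 4.3 gives $\varepsilon=0$. Since $\mathcal E$ is a compact perturbation of $\|\cdot\|_{\mathcal D}^2$, (4.4) follows. This completes the proof of Proposition 4.1. ∎

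### 4.4. Proof of Proposition 4.2

Write
$$\eta(s)=\int_0^\infty\big(f(E)e^{-iEs}+\overline{g(E)}e^{iEs}\big)\,dE.$$
With $F,G$ as in (4.1), let $\mathcal A(E)(f,g)$ be the list of the following quantities:
$$\Pi f-\mathcal R(E)F,\qquad\langle E\rangle^{-1}\operatorname{av}\big((E+\Delta-1)f+F\big),$$
$$\Pi g-\mathcal R(-E)G,\qquad\langle E\rangle^{-1}\operatorname{av}\big((-E+\Delta-1)g+G\big),$$
and $\int(f\bar\phi+g\phi)$ for $\phi$ in a basis of $i\mathcal N$. Let $e(E)$ be the norm of this list. By Plancherel's theorem, $\|e(E)\|_{L^2(dE)}\lesssim e$. For $E\ne1$, the first two entries give
$$|E-1|\,|\operatorname{av}f-\operatorname{av}R(E)F|\lesssim\langle E\rangle e(E).\tag{4.10}$$

**Step 1: $E$ away from $1$.** Suppose that $E\ne1$ and $e(E)=0$. By (4.10) and its analogue for $g$, we have $f=R(E)F$ and $g=R(-E)G$. Then $F$, $G$ and $g$ are Schwartz, and so is $f$ if $E<1$. If $E>1$, then
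$$\operatorname{Im}\int\bar F\,R(E)F=\operatorname{Im}\int Q^2\bar gf=\operatorname{Im}\int\bar gG=0.$$
So $\widehat F$ vanishes on the circle $|\xi|^2=E-1$, and $f$ is again Schwartz. By Lemma 4.3, $\mathcal A(E)$ is injective.

The first and third entries form a compact perturbation of the identity. Hence $\mathcal A(E)$ is bounded below, locally uniformly in $E\neq1$. The bound is uniform as $E\to\infty$, because the first four entries converge in operator norm to $\Pi f$, $\operatorname{av}f$, $\Pi g$, $-\operatorname{av}g$. Thus $\|(f,g)\|\lesssim e(E)$ outside any neighborhood of $1$.

**Step 2: $E$ near $1$.** Let $c=-\frac1{2\pi}\int F$ and $r=(f,g)-c(f_*,g_*)$. The kernel of $\mathcal A(1)$ is spanned by $(f_*,g_*)$. So $\mathcal A(E)$ is uniformly bounded below on the hyperplane $\int F=0$, for small $d=|E-1|$. By (4.7) and (4.10),
$$\|r\|\lesssim e(E)+d|\log d||c|,\qquad d|\log d||c|\lesssim e(E)+d(|c|+\|r\|).$$
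For small $d$, these give $\|r\|+d|c|\lesssim e(E)$.

Finally, put $w(s)=\int\chi(E)c(E)e^{-iEs}dE$, where $\chi\in C_c^\infty((\frac12,\frac32))$ equals $1$ near $1$. This is the convolution of $\int V\eta\,dy$ with a Schwartz function, which gives the $L^q$ bounds. The main estimate follows from Steps 1 and 2 and Plancherel's theorem. ∎

## 5. The modulation equation

Given parameters $\lambda,x,\gamma,b,\beta$ depending on time, let
$$y=\frac{x-x(t)}{\lambda},\qquad\theta=\beta\cdot y-\frac b4|y|^2,\qquad\mathcal U(s)\phi=\lambda^{-1}e^{i\gamma+i\theta}\phi(y),\qquad ds=\frac{dt}{\lambda^2}.$$
We write
$$u=\mathcal U(Q+\varepsilon),\qquad\varepsilon\perp|y|^2Q,\ y_jQ,\ i\Lambda Q,\ i\partial_jQ,\ i\rho.\tag{5.1}$$
By the implicit function theorem, the orthogonality conditions can be imposed, with $C^1$ parameters, as long as $\varepsilon$ is small in $\mathcal H$. Define
$$\tilde u=\mathcal U\varepsilon,\qquad\hat\varepsilon=e^{i\theta}\varepsilon,\qquad a=\|\varepsilon\|_{\mathcal H},\qquad D=\|\hat\varepsilon\|_{\mathcal D}^2+|\beta|^2,\qquad X^2=D+b^2+\lambda^2,$$
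$$\mu=\langle\varepsilon,Q\rangle,\qquad\tilde\mu=\mu+n(\varepsilon),\qquad B=b+J(\varepsilon)/c_Q .$$
Then $(1-P)\varepsilon=\mu\tilde\rho$ for a fixed real $\tilde\rho\in\mathcal N$. If $X\le1$, then $\|\langle y\rangle^{-4}\varepsilon\|_{H^1}\lesssim D^{1/2}$.

**Definition 5.1.** Fix a small absolute constant $\delta_0$. A solution is *near the soliton* on an interval if $|E_{NLS}(u)|\le1$, (5.1) holds there, and
$$X\le\delta_0,\qquad\|\varepsilon\|_4^4\le\delta_0\|\nabla\hat\varepsilon\|_2^2+\lambda^2 .$$

The main result of this section relates the radiation to $\lambda$.

**Theorem 5.1.** *Let $1\le p\le\frac32$ and $0<\vartheta<1$. Suppose that $u$ is near the soliton on $[t_1,T)$, with*
$$X\le K\lambda,\qquad K^{-1}h^{3/2}\le\lambda\le Kh^p.$$
*Then, for small $h\le\vartheta(T-t_1)$, there are locally absolutely continuous functions $w,\omega$ with the following properties. If $\varrho=\|\varepsilon-\Theta(w)\|_{\mathcal H}+|w_s+iw|$, then*
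$$|w|\lesssim h^p,\qquad\|\varrho\|_{L^2(s,\infty)}\lessapprox h^p,\tag{5.2}$$
$$|\tilde\mu|\lessapprox h^{2p}\big(h+\|a\|_{L^2(s,\infty)}\big)+h^p\|\tilde\mu\|_{L^2(s,\infty)}\lesssim h^{2p+1/2},\tag{5.3}$$
$$\big|c_Q\lambda^3\omega_t-\pi|w|^2\big|\le|w|^2+C(|\tilde\mu|+\varrho^2),\tag{5.4}$$
$$\lambda\omega=b+O(|w|^2),\qquad\lambda(t)=\int_t^T\omega\,dt'+O(h^{p+1}).\tag{5.5}$$
*The constants, and the required smallness of $h$, depend only on $K$, $\vartheta$, and a bound for $\|u\|_2$.*

### 5.1. Estimates on the parameters

Assume in this subsection only that $u$ is near the soliton. The identities below are derived for Schwartz solutions, and extend to $H^1$ solutions by density. Substitution in (1.1) gives
$$i\varepsilon_s-\mathcal L\varepsilon+N(\varepsilon)=\mathcal M(Q+\varepsilon),\qquad N(\varepsilon)=Q(2|\varepsilon|^2+\varepsilon^2)+|\varepsilon|^2\varepsilon.\tag{5.6}$$
Here $\mathcal M=im_1\Lambda+im_2\cdot\nabla+m_3+m_4\cdot y-\frac14m_5|y|^2$ is symmetric, and
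$$m_1=\frac{\lambda_s}\lambda+b,\qquad m_2=\frac{x_s}\lambda-2\beta,\qquad m_3=\gamma_s-1+|\beta|^2-\beta\cdot\frac{x_s}\lambda,$$
$$m_4=\beta_s-m_1\beta+\frac b2\frac{x_s}\lambda,\qquad m_5=b_s+b^2-2bm_1 .$$

Differentiate the orthogonality conditions and use the identities of Section 2. The cubic terms are $O(a^2D^{1/2})$, by the Gagliardo–Nirenberg inequality. We find
$$m_j=c_j\mu+q_j(\varepsilon)+O(a|\mu|+a^2X),\qquad c_Qm_5=2\mu+\Gamma(\varepsilon)+O(a|\mu|+a^2X).\tag{5.7}$$
The $q_j$ are quadratic forms bounded on $\mathcal H$, the $c_j$ are constants, and $c_1=0$.

Next, expand $\lambda^2E_{NLS}(u)=E_{NLS}(e^{i\theta}Q+\hat\varepsilon)$. The linear term is
$$\langle-Q-2i\beta\cdot\nabla Q+ib\Lambda Q+|\nabla\theta|^2Q,\varepsilon\rangle.$$
By (5.1), we obtain
$$2\lambda^2E_{NLS}(u)+2\mu=c_Qb^2+\|Q\|_2^2|\beta|^2+\|\nabla\hat\varepsilon\|_2^2-\langle V\varepsilon,\varepsilon\rangle-\tfrac12\|\varepsilon\|_4^4+O(aD+ab^2).\tag{5.8}$$
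In particular,
$$|\mu|+|m|+|\gamma_s-1|\lesssim X^2,\qquad|\lambda_s|+|x_s|\lesssim\lambda X.\tag{5.9}$$

**Lemma 5.2.** *We have*
$$X^2\approx\lambda^2+|\tilde\mu|,\tag{5.10}$$
$$\tilde\mu_s=\mathcal T(\varepsilon)+\tilde\mu L(\varepsilon)+O(X^4)=O(X^3).\tag{5.11}$$
*Here $L$ is a bounded linear form on $\mathcal H$, and $\mathcal T$ is a cubic form. If $\varepsilon=\Theta(w)+r$, then*
$$|\mathcal T(\varepsilon)-\mathcal T(\Theta(w))|\lesssim(X+|w|)(|w|+\|r\|_{\mathcal H})\|r\|_{\mathcal H}.\tag{5.12}$$
*Finally,*
$$B_s\ge\delta D-C(\lambda^2+B^4),\qquad\Big|\frac{\lambda_s}\lambda+B\Big|\lesssim D+\lambda^2+B^4 .\tag{5.13}$$

*Proof.* Replacing $\varepsilon$ by $\hat\varepsilon$ changes each of our localized quadratic forms by $O(Xa^2)$. Also, $(1-P)\hat\varepsilon=O(|\mu|+Xa)$. Add $2n(\varepsilon)$ to (5.8) and apply (4.4) to $P\hat\varepsilon$. For small $\delta_0$, this gives $X^2\lesssim\lambda^2+|\tilde\mu|$. The reverse bound follows from (5.9).

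By (5.6),
$$\mu_s=-\operatorname{Im}\int Q^2\varepsilon^2-\int Q|\varepsilon|^2\varepsilon_2-\langle i\mathcal M\varepsilon,Q\rangle.$$
By (4.3), and because $i\mathcal MQ\in\mathcal N$,
$$\frac d{ds}n(\varepsilon)=\operatorname{Im}\int Q^2(\varepsilon-\mu\tilde\rho)^2+2n\big(\varepsilon,iN(\varepsilon)-i\mathcal M\varepsilon\big).$$
The quadratic terms cancel in the sum. Substituting (5.7) and $\mu=\tilde\mu-n(\varepsilon)$ gives (5.11).

The form $\mathcal T$ consists of $-\int Q|\varepsilon|^2\varepsilon_2$, of $2n(\varepsilon,iQ(2|\varepsilon|^2+\varepsilon^2))$, and of products of forms bounded on $\mathcal H$. So (5.12) follows from the boundedness of $\langle y\rangle^{-1}f_*$ and $g_*$, and from
$$\|\langle y\rangle^{-4}r\|_4^2\lesssim(X+|w|)\|r\|_{\mathcal H}.$$

Now insert (5.8) into the formula for $m_5$. The terms $c_Qb^2$ cancel. Since $\frac d{ds}J(\varepsilon)=\dot J(\varepsilon)+O(a|\mu|+a^3)$, we get
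$$c_QB_s=(H+\dot J)(\hat\varepsilon)+\|Q\|_2^2|\beta|^2+O(\delta_0D+\lambda^2+ab^2).$$
Apply Proposition 4.1(i) to $P\hat\varepsilon$, and Young's inequality to $ab^2$. With the bounds $\mu^2\lesssim D^2+b^4+\lambda^4$ and $b^4\lesssim B^4+D^4$, this gives the first part of (5.13). The second part follows from (5.7) with $j=1$. ∎

By (5.9)–(5.11), $Y=(\lambda^2+|\tilde\mu|)^{1/2}$ satisfies $Y\approx X$ and $|Y_s|\lesssim Y^2$. Therefore, while $u$ stays near the soliton,
$$X(s)\approx X(s_0)\quad\text{and}\quad\lambda(s)\approx\lambda(s_0)\qquad\text{for }|s-s_0|\le\delta/X(s_0).\tag{5.14}$$

**Lemma 5.3.** *Suppose that $u$ is near the soliton on $[t_1,T)$, with $\lambda\lesssim h$ and $|B|\le K\lambda$. Then $X\lesssim_K\lambda$ on $[t_1,T)$.*

*Proof.* We have $s\to\infty$ as $t\to T$, and $X^2\lesssim_K D+\lambda^2$. Integrate (5.13) over $[s_0,s_0+\delta/X(s_0)]$. By (5.14),
$$X(s_0)\lesssim_K\lambda(s_0)+\lambda(s_0)^2/X(s_0)\le2\lambda(s_0).\qquad∎$$

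### 5.2. Estimates on the radiation

We now assume the hypotheses of Theorem 5.1 and prove (5.2). The function $\tilde u$ is bounded in $H^1$. By (5.9), $\lambda$ and $x$ are Lipschitz in $t$. Equation (5.6) is equivalent to
$$(i\partial_t+\Delta)\tilde u=-|\tilde u|^2\tilde u-\lambda^{-2}\mathcal U\mathcal F,\qquad\mathcal F=V\varepsilon+Q(2|\varepsilon|^2+\varepsilon^2)-\mathcal MQ.\tag{5.15}$$
In every polynomially weighted $L^2$ space, $\mathcal F=O(\lambda)$ and $\mathcal F-V\varepsilon=O(\lambda^2)$.

Fix an interval $I=[t_a,t_b]\subset[t_1,T)$ on which $h$ is comparable to a constant, again denoted by $h$. Note that $\|\lambda\|_{L^2(I,ds)}\lesssim h^{1/2}$. Let $\varphi$ be a cutoff supported in $I$, with $|\varphi_t|\lesssim h^{-1}$, so that $|\varphi_s|\lesssim h^p$.

We apply Proposition 4.2 to $\eta=\varphi\varepsilon$, and claim that $e\lessapprox h^p$. By (5.6) and (5.9), the second and third terms in $e$ are $O(h^{p+1/2})$. For the first term, let $z$ solve $(i\partial_t+\Delta)z=-|\tilde u|^2\tilde u$ with $z(t_a)=\tilde u(t_a)$. Then
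$$\varepsilon(s)=\mathcal U(s)^{-1}z+i\int_{s_a}^sU(s,s')\mathcal F(s')\,ds',\qquad U(s,s')=\mathcal U(s)^{-1}e^{i(t-t')\Delta}\mathcal U(s').\tag{5.16}$$

**Step 1: The incoming wave.** The source $|\tilde u|^2\tilde u$ is bounded in $W^{1,4/3}$. By the Strichartz estimates, $\|z\|_{L^2(I,W^{1,q})}\lesssim_q1$ for $2<q<\infty$. Morrey's inequality and the bound $|\theta|\lesssim\lambda\langle y\rangle^2$ give
$$\|\Pi\,\mathcal U^{-1}z\|_{\mathcal H}\lesssim_q\lambda^{2-2/q}\|z\|_{W^{1,q}}.$$
Taking $q$ large, we get $\|\Pi\,\mathcal U^{-1}z\|_{L^2(I,ds;\mathcal H)}\lessapprox h^p$.

**Step 2: The propagator.** Let $\tau=s-s'$, and let primes on parameters denote values at $s'$. The kernel of $U(s,s')$ is
$$k(y,y')=\frac{\lambda\lambda'e^{i\Phi}}{4\pi i(t-t')},\qquad\Phi=\frac{|x-x'+\lambda y-\lambda'y'|^2}{4(t-t')}-(\gamma-\gamma')-\theta(y)+\theta'(y').\tag{5.17}$$
The kernel of $e^{i\tau(\Delta-1)}$ is $k_0=(4\pi i\tau)^{-1}e^{i\Phi_0}$, where $\Phi_0=|y-y'|^2/(4\tau)-\tau$. Write $[k]=k(y,y')-k(0,y')$. Then $|[k_0]|\lesssim\langle y\rangle^2\langle y'\rangle\tau^{-2}$. We claim that
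$$\big|[k]-[k_0]\big|\lesssim\lambda\langle y\rangle^2\langle y'\rangle^2\Big(\frac1\tau+\frac{\lambda\lambda'}{t-t'}\Big).\tag{5.18}$$

Suppose first that $\tau\le\delta/\lambda$. Then $\lambda'/\lambda$ and $(t-t')/(\lambda^2\tau)$ are both $1+O(\lambda\tau)$. Moreover, $|x-x'|\lesssim\lambda^2\tau$ and $\gamma-\gamma'=\tau+O(\lambda)$. So $\Phi-\Phi_0=O(\lambda\langle y\rangle^2\langle y'\rangle^2)$. The ratio of the two amplitudes is $1+O(\lambda\tau)$, and does not depend on $y$. With the bound for $[k_0]$, this gives (5.18).

If $\tau\ge\delta/\lambda$, then $\lambda+\lambda'+|x-x'|\lesssim t-t'$. Hence $|[\Phi]|\lesssim\lambda\langle y\rangle^2\langle y'\rangle$, and $[k]$ and $[k_0]$ separately satisfy the bound in (5.18).

The map $\phi\mapsto\phi/\lambda$ is an isometry from $L^2(ds)$ to $L^2(dt)$. It turns the kernel $\lambda\lambda'/(t-t')$ into $1/(t-t')$. For $s,s'$ in $I$ with $\tau\ge h^p$, both $\tau$ and $t-t'$ lie between fixed powers of $h$. Young's inequality therefore bounds the contribution of (5.18) by $h^p|\log h|$ in operator norm. For $\tau\le h^p$, we use the unitarity of both propagators. We conclude that
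$$\Big\|i\Pi\int_{s_a}^sU(s,s')\mathcal F(s')\,ds'-\mathcal R(1_I\mathcal F)\Big\|_{L^2(I,ds;\mathcal H)}\lessapprox h^{p+1/2}.$$

**Step 3: Conclusion.** Replacing $\mathcal F$ by $V\varepsilon$ costs $O(h^{p+1/2})$. By (4.6), the commutator of $\varphi$ and $\mathcal R$ has norm at most
$$C\int_0^\infty\min(1,h^p\tau)\langle\tau\rangle^{-2}d\tau\lessapprox h^p.$$
Hence $e\lessapprox h^p$.

Take a dyadic partition of unity $\psi_j$ on $\{h\le\vartheta(T-t_1)\}$, and cutoffs $\varphi_j$ equal to $1$ on the support of $\psi_j$. Let $w_j$ be given by Proposition 4.2 for $\varphi_j\varepsilon$, and put $w=\sum\psi_jw_j$. The extra terms $(\psi_j)_sw_j$ are $O(h^{p+1/2})$ in $L^2(ds)$. Summation gives (5.2).

### 5.3. Estimates on $\tilde\mu$

We have $|w|\lesssim a+\varrho$. By (5.11) and (5.12),
$$\tilde\mu_s=\mathcal T(\Theta(w))+\tilde\mu L(\Theta(w))+O\big(h^p(a+\varrho)\varrho+|\tilde\mu|\varrho+\lambda^4\big).$$
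The first two terms are linear combinations of $w^j\bar w^{3-j}$, $\tilde\mu w$ and $\tilde\mu\bar w$. These are derivatives up to small errors:
$$(w^j\bar w^{3-j})_s=i(3-2j)w^j\bar w^{3-j}+O(|w|^2\varrho),\qquad(\tilde\mu w)_s=-i\tilde\mu w+O(|\tilde\mu|\varrho+\lambda^3|w|).$$

Integrate over $(s,\infty)$, using $\tilde\mu\to0$. The boundary terms are $O(h^{3p})$, and $\int(\lambda^4+\lambda^3|w|)\,ds\lesssim h^{2p+1}$. The Cauchy–Schwarz inequality and (5.2) give the first bound in (5.3). The second follows from $a\lesssim\lambda$ and $|\tilde\mu|\lesssim\lambda^2$.

### 5.4. The equation for $\lambda(t)$

We have $\lambda(b/\lambda)_s=m_5+bm_1$. By (5.7) and (4.5),
$$c_Q\lambda(b/\lambda)_s=2\tilde\mu+\pi|w|^2+\kappa_0\operatorname{Re}w^2+O\big(|w|\varrho+\varrho^2+\lambda|\tilde\mu|+\lambda|w|^2\big).$$
Also, $(\operatorname{Im}w^2)_s=-2\operatorname{Re}w^2+O(|w|\varrho)$. Therefore
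$$\omega=\frac1\lambda\Big(b+\frac{\kappa_0}{2c_Q}\operatorname{Im}w^2\Big)$$
satisfies (5.4) for small $h$. Finally, $\lambda_t=(m_1-b)/\lambda$, so
$$\int_t^T|\lambda_t+\omega|\,dt'\lesssim\int_s^\infty\lambda(\lambda^2+|w|^2)\,ds'\lesssim h^{p+1}.$$
This proves (5.5), and completes the proof of Theorem 5.1. ∎

## 6. The blow-up rate as in Theorem 1.2

Rescale so that $|E_{NLS}(u)|\le1$. By (F3) and the Gagliardo–Nirenberg inequality, $u$ is near the soliton on some interval $[t_*,T)$. Moreover, $\lambda\approx\|\nabla u\|_2^{-1}\lesssim h$ there.

**Lemma 6.1.** *For $t$ near $T$, $|B|\lesssim\lambda$.*

*Proof.* By (5.13), for $\kappa\in\{\frac12,1\}$,
$$(B\lambda^{-\kappa})_s\ge\lambda^{-\kappa}(\kappa B^2-CB^4-C\lambda^2).$$
For a large $K$, this is positive whenever $|B|\ge K\lambda$.

Suppose that $B>K\lambda$ at some time. This persists at all later times, so $B\gtrsim\lambda^{1/2}$ from then on. For a large $C_1$, (5.13) gives $(\log\lambda-C_1B)_s\le-B/2$. Thus $\tilde\lambda=\lambda e^{-C_1B}$ satisfies $(\tilde\lambda^{3/2})_t\le-\delta$. This gives $\lambda\gtrsim h^{2/3}$, a contradiction.

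Suppose that $B<-K\lambda$ at a time $t$. Then the same holds on $[t_*,t]$, and (5.13) gives $(\log\lambda+C_1B)_s\ge0$ there. Hence $\lambda(t)\gtrsim\lambda(t_*)$, which is impossible for $t$ near $T$. ∎

By Lemma 5.3, $X\lesssim\lambda$. In particular, $\|\nabla u\|_2=\|\nabla Q\|_2/\lambda+O(1)$. Under (a) or (b), Theorem 5.1 applies. Put $\ell(t)=\int_t^T\omega\,dt'$, so that $\ell/\lambda\to1$ by (5.5). By (5.4),
$$-\ell_{tt}=\omega_t\ge\lambda^{-3}\big(\delta|w|^2-C|\tilde\mu|-C\varrho^2\big).\tag{6.1}$$

**Case (b).** Here $\lambda=h^{\nu+o(1)}$ with $1\le\nu<\frac32$. We may take $p$ arbitrarily close to $\nu$. Suppose that
$$|\tilde\mu|\lessapprox h^{2\nu+\kappa},\qquad\tfrac12\le\kappa<1.\tag{6.2}$$
By (5.3), this holds for $\kappa=\frac12$.

Multiply (6.1) by a nonnegative dyadic cutoff $\varphi$, and integrate by parts twice in $t$. This gives
$$\int\varphi|w|^2\lambda^{-3}dt\lessapprox h^{\nu-1}+h^{\kappa+1-\nu}+h^\nu .$$
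Since $a\lesssim|w|+\varrho$, summing over dyadic intervals yields
$$\|a\|_{L^2(s,\infty)}^2\lessapprox h^{2\nu-1}+h^{\kappa+1}.$$
Also, $\|\tilde\mu\|_{L^2(s,\infty)}\lessapprox h^{\nu+\kappa+1/2}$. By (5.3), we may therefore replace $\kappa$ in (6.2) by $\min(\nu-\frac12,\frac{\kappa+1}2)$.

Since $\nu-\frac12<1$, finitely many repetitions give $|\tilde\mu|\lessapprox h^{3\nu-1/2}$. Hence
$$\int_t^T(|\tilde\mu|+\varrho^2)\lambda^{-3}dt'\lessapprox h^{1/2}.$$
By (6.1), $\omega$ has a limit $\omega_\infty\in(-\infty,\infty]$, and $(\omega-\omega_\infty)_+\lessapprox h^{1/2}$. Since $0<\ell\lesssim h$, the limit is finite and nonnegative. If it were zero, we would have $\lambda\lessapprox h^{3/2}$, contrary to $\nu<\frac32$. So $\lambda/h\to\omega_\infty>0$.

**Case (a).** Here $\lambda\gtrsim h^\nu$ with $1\le\nu<\frac54$. Put $\kappa=\frac12(\frac54-\nu)$. Suppose that $\lambda\lesssim h^p$ for some $p\in[1,\nu]$; this holds for $p=1$. We claim that either $\lambda\gtrsim h$ or $\lambda\lesssim h^{p+\kappa}$.

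If $\omega\le h^{p-1+\kappa}$ near $T$, the second alternative holds. Otherwise there are times $t_2$, arbitrarily near $T$, with $\omega_2:=\omega(t_2)\ge h_2^{p-1+\kappa}$, where $h_2=T-t_2$.

Let $[t_2,t_3]$ be an interval on which $\omega\ge\omega_2/2$. There $\ell$ decreases, and $dt\le2|d\ell|/\omega_2$. Use (5.3) and (5.2) on each dyadic interval, and sum. We obtain
$$\int_{t_2}^{t_3}\frac{|\tilde\mu|}{\lambda^3}dt\lessapprox\omega_2^{-1}h_2^{2p+1/2-2\nu}\le\omega_2h_2^{2\kappa},\qquad\int_{t_2}^{t_3}\frac{\varrho^2}{\lambda^3}dt\lessapprox h_2^{2p-\nu}\le\omega_2h_2^{1/2}.$$
For small $h_2$, (6.1) gives $\omega(t_3)\ge\frac34\omega_2$. By continuity, $\omega\ge\omega_2/2$ on $[t_2,T)$, so $\lambda\gtrsim h$. This proves the claim.

Since $\lambda\gtrsim h^\nu$, the second alternative can be iterated only finitely often. Thus $\lambda\approx h$, and case (b) applies with $\nu=1$. ∎

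## 7. Construction of the solution as in Theorem 1.1

Let $T=0$. After rescaling, we may assume that $\omega_0$, $\|\nabla u^*\|_2$ and $\|u^*\|_4$ are small. A point in $\mathbb R^2$ has zero $H^1$ capacity. So there are $u_j^*\in C_c^\infty(\mathbb R^2\setminus\{0\})$ with $u_j^*\to u^*$ in $H^1$.

Let $u_j$ be given by (F4), with profile $u_j^*$ and speed $\omega_0$. Its energy is $\frac12c_Q\omega_0^2+E_{NLS}(u_j^*)$, which has modulus at most $1$ for large $j$. We omit the index $j$ from the parameters. All constants below are independent of $j$.

The solution $z$ in (F4) is bounded and continuous, and vanishes at $(0,0)$. Hence $u_j$ has a decomposition (5.1) near $t=0$. For each fixed $j$, as $t\to0$,
$$X\to0,\qquad x(t)\to0,\qquad\lambda/h\to\omega_0,\qquad B/\lambda\to\omega_0,\qquad\|\tilde u-u_j^*\|_2\to0.$$

### 7.1. Setup of the bootstrap

Fix a small absolute constant $\delta_1$. By the Gagliardo–Nirenberg inequality for $\tilde u-u_j^*$, the bound $\|\tilde u-u_j^*\|_2\le\delta_1$ implies the $L^4$ condition in Definition 5.1.

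Let $h_0$ be small and let $|t_1|\le h_0$. Suppose that $u_j$ and its decomposition exist on $[t_1,0)$, with
$$X\le\delta_0,\qquad\|\tilde u-u_j^*\|_2\le\delta_1,\qquad\Big|\frac\lambda h-\omega_0\Big|+\Big|\frac B\lambda-\omega_0\Big|\le\frac{\omega_0}2.\tag{7.1}$$
By Lemma 5.3, $X\lesssim\lambda$, so $\tilde u$ is bounded in $H^1$. The last term in (5.15) is bounded in $L^1$, so $\tilde u_t$ is bounded in $H^{-2}$. By interpolation,
$$X\lesssim\lambda\approx h,\qquad\|\tilde u-u_j^*\|_2\lesssim h^{1/3}.\tag{7.2}$$
This improves the first two bounds in (7.1).

By (5.14) and continuity, the solution and (7.2) extend to $[(1+\delta)t_1,0)$, with larger constants. Theorem 5.1, with $p=1$, therefore applies on $[(1+\frac\delta2)t_1,0)$. By (5.2)–(5.5),
$$|\omega(t)-\omega_0|\lesssim\int_t^0\frac{|q|^2}{|t'|}dt'+|t|^{1/4},\qquad q:=\frac{e^{i\gamma}w}{\lambda}=O(1).\tag{7.3}$$

### 7.2. Estimates on $q$

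**Lemma 7.1.** *Fix $h\le|t_1|$. Let $\varphi$ be a cutoff supported in $[(1+\frac\delta2)t_1,0)\cap\{|t|\approx h\}$, with $|\varphi_t|\lesssim h^{-1}$. Then*
$$\|\varphi q\|_{L^2(dt)}\lesssim\frac{h^{1/2}M_j(h)}{|\log h|},\qquad M_j(h):=1+\int_{|\xi|\le h^{-2}}|\widehat{u_j^*}|\,d\xi .$$

*Proof.* Write (5.16) with initial time $0$, so that $z(0)=u_j^*$:
$$\varepsilon(s)=\mathcal U(s)^{-1}z-i\int_s^\infty U(s,s')\mathcal F(s')\,ds'.$$
For $t$ in the support of $\varphi$, apply $\lambda^{-1}e^{i\gamma}\operatorname{av}$ to this identity. The left side is $O(1)$.

The frequencies $|\xi|\le h^{-2}$ of $e^{it\Delta}u_j^*$ contribute $O(M_j(h))$. The rest of $z$ is $O(h)$ in $L^2$, and contributes $O(1)$. By unitarity, the times with $t'-t\le h^2$ also contribute $O(1)$.

For $t'-t\ge h^2$, the phase in (5.17) is
$$\Phi=\gamma'-\gamma+O\Big(\Big(h+\frac{h^2}{t'-t}\Big)\langle y\rangle^2\langle y'\rangle^2\Big).$$
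Since $\mathcal F=O(\lambda)$, this error contributes $O(1)$ as well. Therefore
$$\int_{t+h^2}^0\frac{\Psi(t')}{t'-t}dt'=O(M_j(h)),\qquad\Psi:=\frac{e^{i\gamma}}\lambda\int\mathcal F\,dy=O(1).$$

For a large fixed $C_0$, let $\mathcal I\phi(t)=\int_{h^2}^{C_0h}\phi(t+\tau)\tau^{-1}d\tau$. Moving $\varphi$ inside the last integral costs $O(1)$. Also, $\mathcal I(\varphi\Psi)$ is supported in an interval of length $O(h)$. Hence
$$\|\mathcal I(\varphi\Psi)\|_{L^2(\mathbb R)}\lesssim h^{1/2}M_j(h).\tag{7.4}$$
The symbol $\mathfrak m$ of $\mathcal I$ satisfies
$$|\mathfrak m(\zeta)|\lesssim\min\big(|\log h|,(h^2|\zeta|)^{-1}\big),\qquad\operatorname{Re}\mathfrak m(\zeta)\ge\tfrac14|\log h|-C\ \text{ for }|\zeta|\le h^{-7/4}.\tag{7.5}$$

Let $\tilde q=e^{i\gamma}\bar w/\lambda$ and $r=\lambda+\varrho/\lambda$. By (5.2), $\|r\|_{L^2(dt)}\lessapprox h$ on the support of $\varphi$. By Proposition 4.1(ii) and (5.9),
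$$\Psi=-2\pi q+\tilde q\int G_*+O(r),\qquad q_s=O(r),\qquad\tilde q_s=2i\tilde q+O(r).$$
Thus $2i\varphi\tilde q=\partial_t(\lambda^2\varphi\tilde q)+O(r)$. The upper bounds in (7.5) give $\|\mathcal I(\varphi\tilde q)\|_2\lesssim h^{1/2}$. So (7.4) holds with $q$ in place of $\Psi$.

The lower bound in (7.5) now gives the required estimate for the frequencies $|\zeta|\le h^{-7/4}$ of $\varphi q$. Since $\|\partial_t(\varphi q)\|_2\lessapprox h^{-1}$, the remaining frequencies have norm $\lessapprox h^{3/4}$. ∎

Let $\alpha_{j,k}$ be the $L^2$ norm of $\langle\xi\rangle\widehat{u_j^*}$ on $\{2^{k-1}\le\langle\xi\rangle<2^k\}$. By the Cauchy–Schwarz inequality,
$$\frac{M_j(2^{-l})}l\lesssim d_{j,l}:=\frac1l\Big(1+\sum_{k\le2l+1}\alpha_{j,k}\Big).$$
As $j\to\infty$, the sequences $(\alpha_{j,k})_k$ converge in $\ell^2$. By Hardy's inequality, so do the sequences $(d_{j,l})_l$. Lemma 7.1 and (7.3) now give
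$$|\omega(t)-\omega_0|\lesssim|t|^{1/4}+\sup_j\sum_{2^{-l}\le C|t|}d_{j,l}^2,\qquad t_1\le t<0,\tag{7.6}$$
and the right side tends to $0$ with $t$.

By (5.5), $B/\lambda=\omega+O(h)$ and $\lambda=\int_t^0\omega\,dt'+O(h^2)$. For small $h_0$, this strictly improves the last bound in (7.1). By continuity, every $u_j$ with $j$ large exists on $[-h_0,0)$ and satisfies (7.2) and (7.6) there.

### 7.3. Passage to the limit

On compact subintervals of $[-h_0,0)$, the sequence $u_j$ is bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$. The parameters $\lambda$, $x$ and $e^{i\gamma}$ are uniformly Lipschitz there. Along a subsequence, the parameters converge locally uniformly, and $u_j(t)\rightharpoonup u(t)$ in $H^1$ for every $t$.

By local compactness, $u$ is a weak solution of (1.1) in $L^\infty_{loc}H^1$. Solutions are unique in this class [Ca], so $u\in C([-h_0,0),H^1)$.

Removing the factor $e^{i\theta}$ from $\mathcal UQ$ changes it by $O(h)$ in $L^2$ and by $O(1)$ in $H^1$. The estimates (7.2), (7.6) and $|x_t|\lesssim1$ therefore give all the bounds of Theorem 1.1 for $u_j$, uniformly in $j$. They pass to the weak limit. This proves Theorem 1.1. ∎
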